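\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ep}{\epsilon}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tv}{d_{\textup{TV}}}
\numberwithin{equation}{section}

\begin{document}
\title[Fluctuations without smoothness]{Sharp bounds on fluctuations of random tours and matchings, without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee proved that the shortest tour and the minimal matching of $n$ random points in $\rr^d$ have fluctuations of order at least $n^{(d-2)/2d}$, if the points have a smooth and rapidly decaying density. This paper proves the bound for every law that is not singular, and in a stronger form: up to a total variation error of order $n^{-1/2}$, the optimal length contains an independent Gaussian summand of this size. Optimal bounds for short intervals and for tails are also obtained. Matching upper bounds, including a Gaussian concentration inequality for the minimal matching, show that Chatterjee's order is exact for his densities when $d\ge 3$. It is never exact for them when $d=2$; for Gaussian points in the plane the true order is $\sqrt{\log n}$.
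\end{abstract}

\maketitle
\tableofcontents

\section{Theory}

\subsection{The problem of general laws}
Let $X_1,X_2,\ldots$ be i.i.d.~points in $\rr^d$ with law $\mu$, and let $f$ be the density of the absolutely continuous part of $\mu$. A configuration is a finite set of points, with repetitions allowed. Let $F$ be a measurable function of configurations that is invariant under translations and homogeneous of degree $r>0$, and let
\[
F_n := F(\{X_1,\ldots,X_n\}).
\]
If $F$ is defined only for an even number of points, $n$ is taken to be even. Following \cite{chatterjee}, we say that $F_n$ has fluctuations of order at least $\delta_n$ if for some $c>0$ and all large $n$, no interval of length $c\delta_n$ contains $F_n$ with probability more than $1-c$.

Chatterjee \cite[Theorem 2.1]{chatterjee} showed that a homogeneous functional of size $t_n$ has fluctuations of order at least $n^{-1/2}t_n$. His theorem requires $\mu$ to belong to one of two classes, $\cp(d)$ and $\cp^+(d)$, of positive, smooth and rapidly decaying densities on $\rr^d$ and $[0,\infty)^d$. The proof dilates the whole sample, and this has three limitations.
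\begin{enumerate}
\item The law must be almost invariant under small dilations. Even the uniform law on a cube is excluded. Going beyond these classes is Problem 1 in \cite{chatterjee}, and the minimal matching in the cube is Problem~3.
\item The conclusion only bounds the probability of a short interval away from one.
\item As we will see, the resulting order may be too small.
\end{enumerate}
One cannot drop the assumption on $\mu$ without assuming something about $F$. For uniform points in the unit cube, the range of the first coordinates is close to $1$, but it fluctuates only on the scale $1/n$.

This section gives a deterministic condition on $F$ that removes all three limitations. In Section \ref{appsec} it is verified for the traveling salesman and minimal matching problems. The main result is Theorem \ref{mainthm}, and Theorems \ref{upperthm}, \ref{highthm} and \ref{planethm} show that the method gives the correct order. Throughout, $c$ and $C$ are positive constants whose values may vary between occurrences, $G$ is a standard Gaussian random variable, and $\tv(U,V)$ is the total variation distance between the laws of $U$ and $V$.

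\subsection{Lower bounds via screening}
The condition asks for one local pattern in which the effect of moving a point does not depend on the rest of the configuration.

\begin{defn}\label{screendef}
We say that $F$ has a screened point if there are disjoint closed balls $B_0,\ldots,B_k\subseteq(0,1)^d$, a number $b>0$, and a bounded measurable function $g$ on $B_0\times\cdots\times B_k$, such that the following hold for $x_i\in B_i$.
\begin{enumerate}[\textup{(i)}]
\item For every nonempty configuration $Y$ outside $(0,1)^d$, the quantity $F(Y\cup\{x_0,\ldots,x_k\})-g(x_0,\ldots,x_k)$ does not depend on $x_0$.
\item If $t\ge0$ and $x_0+te_1\in B_0$, then replacing $x_0$ by $x_0+te_1$ increases $g$ by at least $bt$.
\end{enumerate}
\end{defn}

Patterns of this kind were used for locally defined graphs by Avram and Bertsimas \cite{avram}, to bound variances from below, and by Penrose and Peres~\cite{penroseperes}, to prove local limit theorems. The conditioning argument below follows their idea. What is new is that such patterns exist for optimal tours and matchings, which are not locally defined.

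Suppose that $F$ has a screened point, and let $\theta:=\frac12\min_i\vol(B_i)$. Given $\mu$ and $n$, call a cube $Q=z+[0,a)^d$ \emph{good} if
\[
n\mu(Q)\le 2^{d+2}\quad\text{and}\quad \vol(\{x\in Q: na^df(x)<1\})\le\theta a^d.
\]

\begin{thm}\label{keythm}
Suppose that $F$ has a screened point. There are constants $c$ and $C$, depending only on $F$ and $d$, with the following property. Let $n\ge k+2$, let $Q_1,\ldots,Q_m$ be disjoint good cubes with sides $a_1,\ldots,a_m$, and put
\[
v:=\sum_j a_j^{2r},\qquad N:=\frac{v}{\max_j a_j^{2r}}.
\]
If $N\ge C\log n$ and $0<\sigma\le c\sqrt v$, then:
\begin{enumerate}[\textup{(a)}]
\item There is a random variable $Z$, independent of $G$, such that
\[
\tv(F_n, Z+\sigma G)\le CN^{-1/2}.
\]
\item For all $x\in\rr$ and $l\ge0$, $\pp(x\le F_n\le x+l)\le l/\sigma+e^{-cN}$.
\item If $M$ is a median of $F_n$ and $0\le t\le c\sqrt N$, then $\pp(F_n\ge M+t\sigma)$ and $\pp(F_n\le M-t\sigma)$ are both at least $ce^{-Ct^2}$.
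\end{enumerate}
\end{thm}

We need two known facts. Let $\xi_j$ be independent random variables with densities bounded by $K$, and let $S=\sum\lambda_j\xi_j$.
\begin{itemize}
\item The density of $S$ is at most $\sqrt2K(\sum\lambda_j^2)^{-1/2}$. This follows from theorems of Rogozin and Ball; see \cite[Theorem 1.2]{rv}.
\item Suppose that the relative entropy of each $\xi_j$, with respect to the Gaussian law with the same mean and variance, is at most $D$. Then the total variation distance from $S$ to the Gaussian law with its mean and variance is at most $C(D)\var(S)^{-3/2}\sum|\lambda_j|^3\ee|\xi_j-\ee\xi_j|^3$. This is \cite[Theorem 1.1]{bcg}.
\end{itemize}
The relative entropy in the second statement is at most $\frac12\log(2\pi eK^2\var(\xi_j))$.

\begin{proof}[Proof of Theorem \ref{keythm}]
Let $B_{j,i}$ be the image of $B_i$ under the dilation and translation taking $[0,1)^d$ to $Q_j$. Since $Q_j$ is good, $n\mu(B_{j,i})\ge\theta$. Let
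\[
D_j:=\{x\in B_{j,0}: na_j^df(x)\ge1\},
\]
and let $\nu_j$ be $(na_j^d)^{-1}$ times Lebesgue measure on $D_j$. Then $\vol(D_j)\ge\theta a_j^d$, and $\nu_0:=\mu-\sum_{j\ge1}\nu_j$ is a nonnegative measure. Generate each sample point together with a label, so that it has label $j$ and lies in a set $A$ with probability $\nu_j(A)$.

Call $Q_j$ \emph{active} if it contains exactly $k+1$ sample points, one in each $B_{j,i}$, and the point in $B_{j,0}$ has label $j$. Call that point \emph{free}. If the sample size is Poisson with mean $n$, the cubes are active independently, each with probability at least $p:=\theta^{k+1}\exp(-2^{d+2})$. Let $E$ be the event that the sum of $a_j^{2r}$ over active cubes is at least $pv/2$. By Hoeffding's inequality, $E$ fails for the Poisson sample with probability at most $e^{-p^2N/2}$. That sample has size $n$ with probability at least $1/(e\sqrt n)$. Since $N\ge C\log n$, for the original sample we get
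\begin{equation}\label{active}
\pp(E^c)\le e\sqrt n\,e^{-p^2N/2}\le e^{-cN}\le 1/8.
\end{equation}

Let $\mg$ be generated by the labels and the positions of the points that are not free. The active cubes are determined by the labels and the positions of the points with label $0$. So, given $\mg$, the free points are independent and uniform on their sets $D_j$. For an active cube, let $\xi_j$ be the value of $g$ at its $k+1$ points, rescaled to the unit cube. By Definition \ref{screendef}(i), $F_n-\sum a_j^r\xi_j$ is unchanged when one free point moves within its ball. Therefore it does not depend on any of them, and
\[
F_n=\ee(F_n\mid\mg)+S,\qquad S:=\sum_{j\text{ active}}a_j^r\bigl(\xi_j-\ee(\xi_j\mid\mg)\bigr).
\]
(The conditional mean makes sense because $F_n$ is bounded given $\mg$.)

Given $\mg$, the $\xi_j$ are independent and uniformly bounded. By (ii) and Fubini's theorem, their densities are at most $1/(b\theta)$. In particular their variances are bounded below. Thus $s^2:=\var(S\mid\mg)$ is always at most $Cv$, and is at least $cv$ on $E$. On $E$, the first fact above bounds the conditional density of $F_n$ by $Cv^{-1/2}\le 1/\sigma$. With \eqref{active}, this proves~(b).

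By the second fact, on $E$ the conditional law of $S$ is within $CN^{-1/2}$ of the centered Gaussian law with variance $s^2\ge\sigma^2$. So (a) holds with
\[
Z:=\ee(F_n\mid\mg)+(s^2-\sigma^2)_+^{1/2}G',
\]
where $G$ and $G'$ are standard Gaussian, independent of each other and of $\mg$.

For (c), Chebychev's inequality gives $C_1$ such that $\pp(|S|>C_1\sqrt v)\le1/4$. So with probability at least $1/8$, $E$ holds and $\ee(F_n\mid\mg)\ge M-C_1\sqrt v$. Condition on such an outcome. Each term of $S$ has variance at most $Cv/N$. Hence, for any positive integer $q\le cN$, the terms can be split into $q$ groups, each of variance at least $s^2/2q$. The sum over a group is centered, and its fourth moment is at most $C$ times the square of its variance. By the Paley--Zygmund argument it exceeds $c\sqrt{v/q}$ with probability at least $c$. Thus $S\ge c\sqrt{qv}$ with conditional probability at least $c^q$. Taking $q$ to be a large multiple of $1+t^2$ gives the bound for the upper tail. The lower tail is handled in the same way.
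\end{proof}

\subsection{Finding good cubes}
Every law that is not singular has many good cubes. Define
\[
J_r(\mu):=\int_{\{f>0\}}f(x)^{1-2r/d}\,dx\in[0,\infty].
\]

\begin{thm}\label{genthm}
Suppose that $F$ has a screened point. There is $\kappa>0$, depending only on $F$ and $d$, such that the following holds. Take any $\mu$ and any finite $J$ with $0<J\le J_r(\mu)$. Then for all large $n$, conclusions \textup{(a)--(c)} of Theorem \ref{keythm} hold with
\[
\sigma=\kappa\sqrt J\,n^{1/2-r/d},
\]
with $n$ in place of $N$, and with $c$ and $C$ depending also on $\mu$ and $J$.
\end{thm}

\begin{proof}
Let $\mu_s$ be the singular part of $\mu$. By the Lebesgue differentiation theorem and Egorov's theorem, there is a bounded set $A$ with three properties: $f$ is bounded away from $0$ and $\infty$ on $A$; $\int_Af^{1-2r/d}\ge J/2$; and
\begin{equation}\label{lebesgue}
\frac{1}{\vol(Q)}\biggl(\mu_s(Q)+\int_Q|f(y)-f(x)|\,dy\biggr)\to0
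\end{equation}
uniformly in $x\in A$, as the side of the dyadic cube $Q\ni x$ tends to zero.

For each $x\in A$, take the dyadic cube containing $x$ whose side $a$ satisfies $2<na^df(x)\le2^{d+1}$. These sides are all of order $n^{-1/d}$, and by \eqref{lebesgue} all these cubes are good when $n$ is large. The maximal ones are disjoint and cover $A$. Let $a(x)$ be the side of the maximal cube containing $x\in A$. Since that cube is good, \eqref{lebesgue} gives $2<na(x)^df(x)\le2^{d+3}$. Therefore
\[
v\ge\int_Aa(x)^{2r-d}\,dx\ge c(r,d)\,J\,n^{1-2r/d},
\]
and $N$ is of order $n$. Now apply Theorem \ref{keythm}.
\end{proof}

A Gaussian summand turns every limit theorem into a local one.

\begin{cor}\label{tvcor}
Suppose that $F$ has a screened point and $\mu$ is not singular. If $n^{r/d-1/2}(F_n-b_n)$ converges in law along a subsequence, for some constants $b_n$, then it converges in total variation along that subsequence. The limit is a convolution with a nondegenerate Gaussian law, and so has a smooth and strictly positive density.
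\end{cor}

\begin{proof}
By (a), the rescaled variable is within $o(1)$ in total variation of $Z_n+\ep G$, where $\ep>0$ is fixed and $Z_n$ is independent of $G$. The $Z_n$ are tight. Along any further subsequence on which they converge in law, the densities of $Z_n+\ep G$ converge pointwise. Scheff\'e's lemma finishes the proof.
\end{proof}

\subsection{A first example}
Let $d\ge2$ and let $F$ be the length of the minimal spanning tree. Take a cluster with $2d$ points near $\pm e_1,\ldots,\pm e_d$ and a point $x_0$ near $e_1/4$, and suppose that all other points are far away. By Kruskal's algorithm, $F$ is the length $g$ of the minimal spanning tree of the cluster, plus the length of the minimal spanning tree after the cluster is contracted to one vertex.

The second term does not depend on $x_0$, because $x_0$ is never the point of the cluster closest to a distant point. The tree on the cluster is the star with center $x_0$, whose edges are all shorter than the other distances. At the given positions, the derivative of $g$ as $x_0$ moves in the direction $e_1$ is $2(d-1)/\sqrt{17}>0$. After rescaling, this shows that $F$ has a screened point.

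Kesten and Lee \cite{kestenlee} proved that for uniform points in the cube, $n^{1/d-1/2}(F_n-\ee F_n)$ converges in law to a Gaussian. By Corollary \ref{tvcor}, the convergence holds in total variation.

\subsection{Connection with H\'ajek's convolution theorem}
A positive homogeneous function of the sample is a power of an equivariant estimator of scale. In a regular model, H\'ajek's theorem \cite{hajek} says that the limit law of such an estimator has a Gaussian convolution factor. From this point of view, the classes in \cite{chatterjee} are regular scale models. Theorem \ref{genthm} reaches a conclusion of the same kind without any regularity. It also never loses in order: if $F_n$ has the usual size $t_n=n^{1-r/d}\int_{\{f>0\}} f^{1-r/d}$, then the Cauchy--Schwarz inequality gives $n^{-1/2}t_n\le J_r(\mu)^{1/2}n^{1/2-r/d}$.

\section{Applications}\label{appsec}

\subsection{Lower bounds for tours and matchings}
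From now on $d\ge2$, and $L_n$ is either the length of the shortest tour through $X_1,\ldots,X_n$ or, for even $n$, the length of the minimal perfect matching. See \cite{steele} for background. We write
\[
J(\mu):=J_1(\mu)=\int_{\{f>0\}}f^{1-2/d}.
\]
When $d=2$, this is the area of the set $\{f>0\}$.

For tours through uniform points in the square, Rhee \cite{rhee91} proved a lower bound of Gaussian type on the deviation probabilities. Chatterjee \cite[Corollary 2.2 and Theorem 2.3]{chatterjee} obtained fluctuations of order at least $n^{(d-2)/2d}$ for both problems when $\mu$ is in $\cp(d)$ or $\cp^+(d)$, and for tours when $\mu$ is uniform on the cube. Talagrand \cite[Section 11.5]{talagrand} suggested, without proof, the corresponding variance bound for matchings in the cube. Recently Su \cite{su} studied the fluctuations of planar tours by comparing the length with a sum of local lengths. The following theorem covers both problems, all dimensions and all laws that are not singular. No moments are assumed.

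\begin{thm}\label{mainthm}
For each $d\ge2$ there is $\kappa_d>0$ with the following property. Let $\mu$ be any probability measure on $\rr^d$ that is not singular. Take any finite $J$ with $0<J\le J(\mu)$, and let
\[
\sigma_n:=\kappa_d\sqrt J\,n^{(d-2)/2d}.
\]
There are $c$ and $C$, depending only on $\mu$ and $J$, such that for all large $n$:
\begin{enumerate}[\textup{(a)}]
\item $\tv(L_n,Z_n+\sigma_nG)\le Cn^{-1/2}$ for some $Z_n$ independent of $G$.
\item $\pp(x\le L_n\le x+l)\le l/\sigma_n+e^{-cn}$ for all $x\in\rr$ and $l\ge0$.
\item If $M_n$ is a median of $L_n$ and $0\le t\le c\sqrt n$, then $\pp(L_n\ge M_n+t\sigma_n)$ and $\pp(L_n\le M_n-t\sigma_n)$ are both at least $ce^{-Ct^2}$.
\end{enumerate}
In particular, $L_n$ has fluctuations of order at least $n^{(d-2)/2d}$.
\end{thm}

By Theorem \ref{genthm}, it suffices to find screened points. The difficulty is that a long edge, whose direction is dictated by distant points, may pass through the pattern and pick up the point that we wish to screen. We control such edges by a compactness argument. Isolated clusters were used to force local structure in optimal tours by Frieze and Pegden \cite{friezepegden}, for a different purpose.

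Consider a sequence of configurations, each with an optimal matching or an optimal oriented tour. Suppose that each has a fixed number of labelled \emph{inner} points, which converge, and a nonempty set of \emph{outer} points, whose least distance from the origin tends to infinity. An edge between an inner point and an outer point $z$ is \emph{long}, and its direction is $z/|z|$. A \emph{pass} of a tour is a maximal string of consecutive inner points. After passing to a subsequence, we may assume that the pattern of edges at the inner points is constant and that the directions of the long edges converge. We call this a \emph{limiting sequence}.

If $x$ is bounded, $|z|\to\infty$ and $z/|z|\to u$, then $|z-x|=|z|-u\cdot x+o(1)$. So define the \emph{reduced cost}, in the limit, to be the total length of the edges between inner points, minus the sum of $u\cdot x$ over the long edges, where $x$ is the inner endpoint and $u$ is the direction. By optimality, the reduced cost cannot be lowered by rearranging the inner edges and reattaching the long edges, provided that the result is a matching or a tour, respectively. In particular, the passes of a tour may be replaced by the same number of nonempty disjoint paths covering the inner points.

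\begin{lmm}\label{longlmm}
In a limiting sequence, a matching has at most two long edges, and if there are two, their directions are opposite. A tour has at most two passes. If there are two, then for some $u$ the two long edges of each pass have directions $u$ and $-u$, in some order.
\end{lmm}

\begin{proof}
By the triangle inequality,
\[
|z|+|z'|-|z-z'|\ge\min\{|z|,|z'|\}\biggl(2-\biggl|\frac z{|z|}-\frac{z'}{|z'|}\biggr|\biggr).
\]
Thus, if two long edges ending at $z$ and $z'$ can be exchanged for the edge $zz'$ at a bounded additional cost, their limiting directions are opposite.

In a matching, any two long edges $xz$ and $x'z'$ can be exchanged for $xx'$ and $zz'$. In a tour, the same exchange is allowed for any two long edges that enter the set of inner points. Three unit vectors cannot be pairwise opposite, which gives the bounds on the numbers. Finally, if there are two passes, either one can be bypassed and its points inserted into the other. So the two long edges of each pass are opposite.
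\end{proof}

\begin{lmm}\label{matchlmm}
Consider a limiting sequence of matchings with six inner points. Suppose that four of them tend to $\pm e_1$ and $\pm2e_1$, and the other two, $x_0$ and $x_1$, tend to $e_2$. Then $x_0$ is matched with $x_1$.
\end{lmm}

\begin{proof}
Suppose that instead they have partners $y$ and $y'$. By parity and Lemma \ref{longlmm}, there are either no long edges or two, with directions $\pm u$. Let $\alpha:=|u\cdot e_1|$ in the second case.

If $y$ and $y'$ are both inner, using the edges $x_0x_1$ and $yy'$ lowers the reduced cost, because $e_2$ is not on the first axis.

If both are outer, the four points on the axis are matched among themselves, and the reduced cost is at least $2$. We can instead use $x_0x_1$, match $-e_1$ with $-2e_1$, and attach the long edges to $e_1$ and $2e_1$. The better way of doing this has reduced cost $1-\alpha<2$.

It remains to treat the case where $y$ is inner and $y'$ is outer, with direction $u$. Write $y$ also for its limit. Comparison with the edges $x_0x_1$ and $yy'$ gives $|e_2-y|-u\cdot e_2\le-u\cdot y$. This forces equality and $u=(e_2-y)/|e_2-y|$. Hence $\alpha\ge2^{-1/2}$, and the edges at $x_0$ and $x_1$ together contribute $-u\cdot y=\alpha|y|\ge\alpha$. The other long edge contributes at least $-2\alpha$, and the remaining inner edge at least $1$. So the reduced cost is at least $1-\alpha\ge0$. But we can use $x_0x_1$, match $e_1$ with $-e_1$, and attach the long edges to $\pm2e_1$, with reduced cost $2-4\alpha<0$. All three cases are therefore impossible.
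\end{proof}

\begin{lmm}\label{tourlmm}
Let $e$ be a unit vector. Consider a limiting sequence of tours in which four inner points tend to $\pm e$ and $\pm3e$, and the remaining inner points, called central, tend to $0$. Suppose that there is at least one central point.
\begin{enumerate}[\textup{(i)}]
\item If a tour edge joins a central point to a point $z$ that is not central, then $z/|z|$ tends to $e$ or $-e$.
\item If there is exactly one central point and no long edge has direction $\pm e$, then its neighbors in the tour are the points tending to $e$ and $-e$.
\end{enumerate}
\end{lmm}

\begin{proof}
Identify the line $\rr e$ with $\rr$. In (i), only long edges need to be considered.

Suppose that there are two passes. Let $u$ be as in Lemma \ref{longlmm}, and let $\alpha:=|u\cdot e|$. If $\alpha=1$, there is nothing to prove, so let $\alpha<1$. The reduced cost of a pass is at least $1-\alpha$ times its length, with equality if it is monotone in the appropriate direction. Two paths covering $\{-3,-1,0,1,3\}$ cross all but at most one of the gaps. So their total length is at least $4$, with equality exactly when one of them is the single point $3$ or $-3$ and the other is monotone. The passes must be of this form, and (i) and (ii) follow.

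Suppose that there is one pass, from $s$ to $t$. Its reduced cost is its length minus $\alpha s+\beta t$, where $\alpha,\beta\in[-1,1]$ are the components along $e$ of the directions of its long edges. By symmetry, assume that it visits $-3$ before $3$. Then its length is at least $(s+3)+6+(3-t)$. So its reduced cost exceeds that of the monotone path from $-3$ to $3$ by at least
\[
(1-\alpha)(s+3)+(1+\beta)(3-t).
\]
Both terms are nonnegative, so both vanish. Thus $s=0$ forces $\alpha=1$, and $t=0$ forces $\beta=-1$, which proves (i). Under the hypothesis of (ii), we get $s=-3$ and $t=3$. The pass is then monotone by optimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For tours, consider the nine sites
\[
0,\quad\pm\delta e_2,\quad\pm3\delta e_2,\quad\pm e_1,\quad\pm3e_1.
\]
Place one point within distance $\delta^2$ of each site, and add any nonempty configuration $Y$ outside the ball of radius $1/\delta$ about the origin. Let $x_0$ be the point near $0$, and let $x_1,x_2$ be the points near $\pm\delta e_2$. We claim that if $\delta$ is small enough, then in every optimal tour the neighbors of $x_0$ are $x_1$ and $x_2$.

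If not, take a limiting sequence of counterexamples with $\delta\to0$. Apply Lemma \ref{tourlmm}(i) with $e=e_1$ and five central points. It shows that every edge leaving these five points has limiting direction $\pm e_1$. Now magnify by $1/\delta$, and regard only these five points as inner. Lemma \ref{tourlmm}(ii) applies with $e=e_2$ and gives a contradiction. This proves the claim.

Fix such a $\delta$. The length of the optimal tour equals
\[
g:=|x_0-x_1|+|x_0-x_2|
\]
plus the length of the shortest path from $x_1$ to $x_2$ through all points other than $x_0$. This is condition (i) of Definition \ref{screendef}. Take balls of radius $\delta^2/8$ centered at the sites, except that $B_0$ is shifted by $\delta^2e_1/2$. Then the first coordinate of $x_0$ exceeds those of $x_1$ and $x_2$ by at least $\delta^2/4$, which gives condition (ii). Finally, shrink and translate the picture so that the ball of radius $1/\delta$ lies in the unit cube.

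For matchings, use the six sites of Lemma \ref{matchlmm}, with $e_2$ counted twice. The same compactness argument shows that for small $\delta$, every optimal matching contains the edge $x_0x_1$. Take $g:=|x_0-x_1|$ and choose the balls as before. Thus both functionals have a screened point, and Theorem \ref{genthm} applies with $r=1$.
\end{proof}

\subsection{Upper bounds}
Let $W_n$ be the minimum of $\sum|e|^2$ over all spanning trees of $X_1,\ldots,X_n$, where $|e|$ is the length of an edge. It is attained by the minimal spanning tree. We will use the standard space-filling curve bound~\cite{steele}: any $m$ points in a cube of side $a$ in $\rr^d$, $d\ge 2$, have a spanning path with
\begin{equation}\label{curve}
\sum|e|^2\le C_d\,a^2m^{1-2/d}.
\end{equation}

For tours, upper bounds are classical. Deleting $X_i$ changes the length by at most twice the distance $\rho_i$ from $X_i$ to its nearest neighbor. So the Efron--Stein inequality gives
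\begin{equation}\label{es}
\var(L_n)\le4\,\ee\sum_i\rho_i^2\le8\,\ee W_n.
\end{equation}
Rhee and Talagrand \cite{rheetalagrand} proved Gaussian concentration in the square.

Matchings are harder, because moving one point leaves its partner unmatched. The bounds of Rhee \cite{rhee94} and Talagrand \cite[Section 11.5]{talagrand} lose powers of $\log n$. Feng \cite{feng} recently removed these from the variance, under a partition condition that holds for the uniform law on the cube. The next theorem has no condition on the law and bounds all moments. Three devices in its proof appear in \cite{feng}: an ordering in the cube of a tree, the encoding of parities by bits on a path, and moving points in pairs. Here they are applied to a doubled sample instead of a fixed partition.

\begin{thm}\label{upperthm}
There is a universal constant $C$ such that for any $\mu$, any even $n$ and any $p\ge2$, the length of the minimal matching satisfies
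\[
\|L_n-\ee L_n\|_p\le C\sqrt p\,\bigl\|W_{2n}^{1/2}\bigr\|_p
\]
whenever the right side is finite. In particular, for every law on $[0,1]^d$ and all $t\ge 0$,
\[
\pp\bigl(|L_n-\ee L_n|\ge tn^{(d-2)/2d}\bigr)\le C_de^{-c_dt^2}.
\]
\end{thm}

By Theorem \ref{mainthm}(c), the last inequality is optimal up to constants in the range $t\le c\sqrt n$, for each law on the cube that is not singular.

\begin{proof}
Condition on $X_1,\ldots,X_{2n}$. We first order these points by Sekanina's construction \cite{sekanina}. Walk around the minimal spanning tree in depth-first order. Record each vertex of even depth at its first visit, and each vertex of odd depth at its last visit. An unrecorded visit at even depth is preceded by a recorded visit, and one at odd depth is followed by a recorded visit. So consecutive records are at most three steps apart. Let $v_1,\ldots,v_{2n}$ be the resulting order and let $\ell_i:=|v_i-v_{i+1}|$. Since the walk uses each edge twice,
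\[
w^2:=\sum_i\ell_i^2\le6W_{2n}.
\]

For $T\subseteq\{1,\ldots,2n\}$ of even size, let $M(T)$ be the length of the minimal matching of $\{v_i:i\in T\}$. Adding the edge $v_iv_{i+1}$ to a matching and taking shortcuts shows that
\begin{equation}\label{lip}
|M(T\triangle\{i,i+1\})-M(T)|\le\ell_i.
\end{equation}
Let $T$ be a uniformly random set of even size, and let $\bar M:=\ee M(T)$. The parities of $|T\cap\{1,\ldots,i\}|$, for $1\le i<2n$, are independent fair bits that determine $T$. Flipping the $i$th bit replaces $T$ by $T\triangle\{i,i+1\}$. So the bounded differences inequality gives
\begin{equation}\label{cube}
\|M(T)-\bar M\|_p\le C\sqrt p\,w.
\end{equation}

We now transfer this to sets of size exactly $n$. Call a pair $\{2j-1,2j\}$ full, split or empty if $T$ contains two, one or none of its elements. Let $\Pi$ record the split pairs and the element of $T$ in each, and let $u$ be the number of other pairs. Then $u$ is a Binomial$(n,1/2)$ variable conditioned to be even. Given $\Pi$, these $u$ pairs are full or empty independently with equal probabilities. If $B$ of them are full, then $|T|=n$ if and only if $B=u/2$.

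Let $q:=|B-u/2|$. Obtain $T^*$ from $T$ by switching $q$ uniformly chosen pairs of the more numerous type, full or empty, to the other type. Given $\Pi$, the set $T^*$ is uniform among the sets of size $n$ compatible with $\Pi$. So $T^*$ is uniform among all sets of size $n$ once the probability is weighted by
\[
h(\Pi):=\frac{\pp(|T|=n\mid\Pi)}{\pp(|T|=n)}\le C\Bigl(\frac n{u+1}\Bigr)^{1/2}.
\]
Note that $\ee h^2\le C$.

By \eqref{lip}, $|M(T^*)-M(T)|\le D$, where $D$ is the sum of $\ell_{2j-1}$ over the switched pairs. If $u=0$, then $D=0$. Otherwise, given $\Pi$ and $q$, the switched pairs form a uniform subset of size $q$ of the $u$ pairs. So $D$ has conditional mean at most $qw/\sqrt u$. Any $i$ given pairs are all switched with probability at most $(q/u)^i$. Expanding the product, we see that for $\lambda\ge0$ the conditional mean of $e^{\lambda D}$ is no larger than if the pairs were switched independently with probability $q/u$. Hoeffding's argument then gives
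\[
\pp\bigl(D> (q/\sqrt u+t)w\bigm|\Pi,q\bigr)\le e^{-2t^2}.
\]
Also $\pp(q/\sqrt u> t\mid\Pi)\le2e^{-2t^2}$. Hence $\ee(D^p\mid\Pi)\le(C\sqrt p\,w)^p$. If $U$ is a uniformly random set of size $n$, then \eqref{cube} and the Cauchy--Schwarz inequality yield
\[
\|M(U)-\bar M\|_p\le\bigl(\ee\, h|M(T)-\bar M|^p\bigr)^{1/p}+\bigl(\ee\, hD^p\bigr)^{1/p}\le C\sqrt p\,w.
\]
The same bound holds for the complement $U^c$.

Now remove the conditioning. A uniformly random division of the $2n$ points into two halves produces two independent samples of size $n$. So $M(U)$ and $M(U^c)$ are independent copies of $L_n$, and by Jensen's inequality,
\[
\|L_n-\ee L_n\|_p\le\|M(U)-M(U^c)\|_p\le C\sqrt p\,\bigl\|W_{2n}^{1/2}\bigr\|_p.
\]
The tail bound follows from \eqref{curve} and Markov's inequality, with $p$ of order $t^2$.
\end{proof}

\subsection{The order of fluctuations in dimensions three and higher}
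The theorem of Beardwood, Halton and Hammersley \cite{bhh} says that the length of the optimal tour depends on a compactly supported law, to first order, only through $\int f^{1-1/d}$. The next result is an analogue for the variance, up to constants that depend only on the dimension.

\begin{thm}\label{highthm}
Let $d\ge3$, and suppose that $\ee|X_1|^p<\infty$ for some $p>2d/(d-2)$. Then $J(\mu)<\infty$, and for both tours and matchings,
\[
c_dJ(\mu)\le\liminf_{n\to\infty}\frac{\var(L_n)}{n^{1-2/d}}\le\limsup_{n\to\infty}\frac{\var(L_n)}{n^{1-2/d}}\le C_dJ(\mu).
\]
Moreover, $L_n$ has fluctuations of order at least $n^{(d-2)/2d}$ if and only if $\mu$ is not singular.
\end{thm}

\begin{proof}
The lower bounds follow from Theorem \ref{mainthm}(b). By \eqref{es} and Theorem \ref{upperthm}, it remains to bound $\ee W_n$. Let $\Lambda_j:=[-2^j,2^j)^d$ and $H_j:=\Lambda_j\setminus\Lambda_{j-1}$. The moment condition gives $\sum_{j\ge1}4^j\mu(H_j)^{1-2/d}<\infty$. By H\"older's inequality, this implies $J(\mu)<\infty$.

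Fix $i$ and divide $\Lambda_i$ into dyadic cubes of side $a$. Let $f_a$ equal $\mu(Q)/a^d$ on each of these cubes $Q$. Apply \eqref{curve} to the points in each cube, and to the points in each $H_j$ with $j>i$. The paths in the small cubes can be joined together at a cost bounded in $n$. The path in an occupied shell $H_j$ can be joined to a point of $\Lambda_{j-1}$, if there is one, at a cost of at most $C_d4^j$. By Jensen's inequality,
\[
\limsup_{n\to\infty}\frac{\ee W_n}{n^{1-2/d}}\le C_d\int_{\Lambda_i}f_a^{1-2/d}+C_d\sum_{j>i}4^j\mu(H_j)^{1-2/d}.
\]
As $a\to0$, $f_a\to f$ almost everywhere. The functions $f_a^{1-2/d}$ are uniformly integrable on $\Lambda_i$, because $\int f_a\le1$. Letting $a\to0$ and then $i\to\infty$ gives the bound $C_dJ(\mu)$. If $\mu$ is singular, this is zero, which proves the last assertion.
\end{proof}

All laws in $\cp(d)$ and $\cp^+(d)$ satisfy the moment condition. So for $d\ge3$ the bound of \cite[Corollary 2.2]{chatterjee} is of the correct order, which settles the question about upper bounds raised after that corollary. The exponent $2d/(d-2)$ itself does not suffice. With this value of $p$, a density that behaves like $|x|^{-d-p}(\log|x|)^{-d/(d-2)}$ at infinity has a finite $p$th moment, but $J(\mu)=\infty$.

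\subsection{The order of fluctuations in the plane}
Let $d=2$. If $\mu$ has bounded support and is not singular, the results above show that the fluctuations are of order exactly $1$. But every law in $\cp(2)$ or $\cp^+(2)$ has $J(\mu)=\infty$. Then $J$ can be taken arbitrarily large in Theorem \ref{mainthm}, and so
\[
\lim_{n\to\infty}\sup_{x\in\rr}\pp(x\le L_n\le x+l)=0\quad\text{for every }l.
\]
Thus the lower bound of order $1$ in \cite{chatterjee} is not sharp for any law in these classes. For log-concave densities we can find the true order.

\begin{thm}\label{planethm}
Let $\mu$ have a log-concave density $f$ on $\rr^2$, and let $A_n$ be the area of $\{f\ge1/n\}$. For both tours and matchings, there are $c$ and $C$ depending only on $f$ such that for all large $n$,
\[
cA_n\le\var(L_n)\le CA_n.
\]
Moreover, conclusions \textup{(a)--(c)} of Theorem \ref{keythm} hold with $\sigma=c\sqrt{A_n}$ and with $n^{2/3}$ in place of $N$.
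\end{thm}

For example, the fluctuations are of order exactly $\sqrt{\log n}$ for Gaussian points, and exactly $\log n$ for points with independent exponential coordinates.

\begin{proof}
Take $f$ to be upper semicontinuous, and translate so that $f\ge c$ on the disk $B(0,\rho)$ for some $\rho>0$. For large $n$, the compact convex set $K:=\{f\ge1/n\}$ contains this disk, so its perimeter is at most $2A_n/\rho$. Since $f(x)\le Ce^{-c|x|}$, we have $K\subseteq B(0,C\log n)$. By log-concavity, for $0<\lambda<1$,
\begin{equation}\label{inside}
f\ge cn^{-\lambda}\quad\text{on }\lambda K+B(0,(1-\lambda)\rho).
\end{equation}

For the lower bounds, take $\lambda=1/3$. The concave function $\log f$ is bounded in absolute value by $C\log n$ on the $2\rho/3$-neighborhood of $K/3$. Hence it is $C\log n$-Lipschitz on the $\rho/3$-neighborhood. Consider the maximal dyadic squares that meet $K/3$ and satisfy $n\mu(Q)\le16$. By \eqref{inside}, their sides are at most $Cn^{-1/3}$. The parent of such a square has mass greater than $16/n$, and $f$ varies on it by a factor $1+o(1)$. So these squares are good. They cover $K/3$, which gives $v\ge A_n/9$ and $N\ge cn^{2/3}$. Theorem \ref{keythm} now gives all the lower bounds.

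Applying \eqref{inside} with $2n$ in place of $n$ shows that $A_{2n}\le9A_n$ for large $n$. So for the upper bound it suffices to prove that $\ee W_n\le CA_n$. Let $\ep:=(\log n)^{-1/2}$ and $K^\pm:=(1\pm\ep)K$. Let $E$ be the event that all sample points are in $K^+$, and every point of $K^-$ is within distance $1$ of a sample point.

For $s>1$, log-concavity gives $nf\le(nf(0))^{1-s}$ on the boundary of $sK$. Hence
\[
n\mu(\rr^2\setminus K^+)\le\int_{1+\ep}^\infty(nf(0))^{1-s}\,2sA_n\,ds\le Ce^{-c\sqrt{\log n}}.
\]
By \eqref{inside}, each disk of radius $\ep\rho$ centered in $K^-$ has mass at least $c\ep^2e^{\sqrt{\log n}}/n$. A union bound over a $1/2$-net of $K^-$ now gives $\pp(E^c)\le Ce^{-c\sqrt{\log n}}$. By \eqref{curve}, $W_n\le C\max_i|X_i|^2$, and so $\|W_n\|_2\le C(\log n)^2$. Therefore $\ee(W_n;E^c)\to0$.

Suppose that $E$ holds. Let $m(t)$ be the number of edges of the minimal spanning tree that are longer than $t$. Then $m(t)+1$ is the number of components of the graph joining sample points at distance at most $t$. For $t\ge4$, the sample points within distance $t/2$ of the convex set $K^-$ all lie in one component. Choose a point from each of the other components. The disks of radius $t/4$ about these points are disjoint, lie in $K^++B(0,t/4)$, and avoid $K^-+B(0,t/4)$. By Steiner's formula, the areas of these two sets differ by at most $C\ep tA_n$. Thus $m(t)\le C\ep A_n/t$ for $t\ge4$. Also $m(t)=0$ for $t>C\ep\log n$, since every point of $K^+$ is then within $t/2$ of $K^-$. Consequently,
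\[
\sum_{|e|>4}|e|^2=16\,m(4)+\int_4^\infty2t\,m(t)\,dt\le C\ep A_n(1+\ep\log n)\le CA_n.
\]
Finally, the minimal spanning tree also minimizes $\sum\min\{|e|,4\}^2$. The set $K^+$ meets at most $CA_n$ squares of the unit grid. Applying \eqref{curve} in each square and joining the paths arbitrarily shows that this sum is at most $CA_n$. Hence $W_n\le CA_n$ on $E$.
\end{proof}

\subsection{Singular laws}
A singular law may never produce the patterns used above. The order of fluctuations can still be found for regular fractals and submanifolds, by combining Lemma \ref{longlmm} with the antichain argument of Erd\H{o}s \cite{erdos}. Call a compactly supported law $s$-regular if $ct^s\le\mu(B(x,t))\le Ct^s$ for all $x$ in its support and $0<t\le1$.

\begin{thm}
Let $\mu$ be $s$-regular for some $s>1$. For both tours and matchings, there is $C$ depending only on $\mu$ such that for all $x\in \rr$ and $l\ge n^{-1/s}$,
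\[
\pp(x\le L_n\le x+l)\le\frac{Cl}{n^{1/2-1/s}}.
\]
The variance is of order exactly $n^{1-2/s}$ for tours, and also for matchings if $s>2$.
\end{thm}

\begin{proof}
We may assume that $n$ is large. Let $a:=n^{-1/s}$, and let $k$ be a large constant. For $z$ in the support, regularity gives $k$ points of the support in $B(z,a/2)$ at mutual distances at least $3ba$, where $b=ck^{-1/s}$. Call a $k$-tuple \emph{spread} if it has one point within distance $ba$ of each of these, and \emph{collapsed} if it lies in $B(z,a/k)$.

By Lemma \ref{longlmm} and compactness, there is $R=R(k,d)$ with the following property: if $k$ points lie in $B(z,a)$ and all others lie outside $B(z,Ra)$, then at most four edges of an optimal solution leave the $k$-tuple. Take an optimal solution with a spread tuple, and move the tuple to a collapsed one, keeping the same edges. The edges inside the tuple had total length at least $(k-4)ba/2$, and now have total length at most $2a$. Each of the at most four other edges at the tuple grows by at most $2a$. Since $s>1$, we can fix $k$ so large that the optimal length always drops by at least $a$.

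Choose $cn$ disjoint balls of radius $Ra$ centered in the support. Given that such a ball contains exactly $k$ sample points, they are spread with probability at least some constant $p>0$, and collapsed with probability at least $p$. So we can generate them in such a way that, with probability $2p$, a fair coin chooses between a spread tuple and a collapsed tuple drawn in advance. As in \eqref{active}, at least $cn$ coins are used, except with probability at most $e^{-cn}$. Given everything else, $L_n$ is a function of the coins that increases by at least $a$ in each coordinate. The outcomes for which $L_n\in[x,x+a)$ form an antichain. By Sperner's theorem they have probability at most $Cn^{-1/2}$. This proves the first claim, and with it the lower bound on the variance.

For tours, $\ee\rho_1^2\le Cn^{-2/s}$, and \eqref{es} gives the upper bound. For matchings, the minimal spanning tree has at most $\min\{n,Ct^{-s}\}$ edges longer than $t$. So $W_n\le Cn^{1-2/s}$ when $s>2$, and Theorem \ref{upperthm} applies.
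\end{proof}

\section{Open problems}
The following questions are not answered by this paper.
\begin{enumerate}
\item Theorem \ref{mainthm} is not a central limit theorem. For tours in $d\ge3$, is the remaining summand $Z_n$ asymptotically Gaussian when $\mu$ is uniform on the cube? By Corollary \ref{tvcor}, convergence in law would imply convergence in total variation.
\item For matchings, is $\var(L_n)\ge c_d\,\ee W_{2n}$ for every law on $\rr^d$ and every even $n$? With Theorem \ref{upperthm}, this would give the order of the variance for all singular laws.
\item Does the length of the Steiner minimal tree have a screened point?
\end{enumerate}

\end{document}
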